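\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\renewcommand{\labelenumi}{{\rm \theenumi}}
\renewcommand{\theenumi}{{\rm(\arabic{enumi})}}
\renewcommand\phi{\varphi}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\OO{\mathcal O}
\def\kk{\Bbbk}
\def\MM{\mathsf M}
\def\LL{\mathsf L}
\def\RR{\mathsf R}
\def\rr{\mathsf r}
\def\ch{\mathop{\rm ch}\nolimits}
\def\End{\mathop{\rm End}\nolimits}
\def\Ind{\mathop{\rm Ind}\nolimits}
\def\id{{\rm id}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[Modular reduction of real simple modules]{On modular reduction of real simple modules over quiver Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

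\begin{document}

\begin{abstract}
We prove that every real simple module over a symmetric quiver Hecke algebra remains simple and real
after reduction modulo any prime. The same holds in all symmetrizable types for real simple modules
that have an affinization. Thus in symmetric type every real element of the dual canonical basis is the character of a simple
module over every field, and the conjectures of Kleshchev--Ram and James hold for real modules with no restriction on the characteristic.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{VV} and~\cite{R2}, Varagnolo--Vasserot and Rouquier identified the simple modules over a symmetric quiver Hecke algebra
in characteristic zero with the elements of the dual canonical basis. Kleshchev and Ram conjectured in~\cite{KR} that
in finite type the characters of simple modules do not depend on the characteristic. In affine type $A$, the corresponding
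statement for primes exceeding the weight of the block is James's conjecture~\cite{J}.

Williamson disproved both conjectures~\cite{W1},~\cite{W2}. His counterexamples come from torsion in intersection cohomology,
which can involve exponentially large primes~\cite{W2} and is far from rare~\cite{BT}. So instead of bounding the prime,
it is natural to ask which simple modules stay simple modulo {\it every} prime.

A simple module $M$ is called {\it real} if its convolution square $M\circ M$ is simple. This notion goes back to Leclerc~\cite{L},
who found the first non-real elements of dual canonical bases of finite type. Irreducibility modulo all primes is known for
cuspidal modules of real roots~\cite{K}. It is also known for the modules corresponding to cluster monomials,
by the monoidal categorification of Kang, Kashiwara, Kim and Oh~\cite{KKKO2} (see also McNamara~\cite{M}).
All these modules are real. The reachability conjecture of Hernandez and Leclerc~\cite{HL} predicts that, in a monoidal
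categorification of this kind, every real simple module is a cluster monomial. It therefore predicts that such real modules never
decompose modulo a prime. Reachability has been proved in special cases, for example the acyclic one~\cite{S}.
As far as I know, its consequence for modular reduction has remained open in general.

We prove this consequence here (Theorem~\ref{theorem:main}) for all real simple modules over all symmetric quiver Hecke algebras.
Neither cluster structures nor geometry are used, and the module need not belong to the category of a unipotent cell.
The theorem also holds for an arbitrary symmetrizable Cartan matrix and arbitrary parameters, provided that the module has an
{\it affinization} in the sense of Kashiwara and Park~\cite{KP}. This condition is automatic in the symmetric case.

Our tool is the $R$-matrix of Kang, Kashiwara and Kim~\cite{KKK}. It is a matrix of polynomials in a spectral parameter $z$.
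For a real module, its lowest coefficient in $z$ is a nonzero scalar. The main point is that this scalar is divisible by no prime,
because the determinant of the whole matrix is a unit times a power of $z$ (Lemmas~\ref{lemma:det} and~\ref{lemma:unit}).
A scalar $R$-matrix forces simplicity (Lemma~\ref{lemma:scalar}). This last step adapts an argument of~\cite{KKKO1}.
In the non-symmetric case, a given affinization need not have a good reduction, and we first replace it with one that has
(Lemma~\ref{lemma:integral}).

The method also says something about modules that are not real. Convolution with a real module does not change decomposition
numbers as long as the product is simple (Theorem~\ref{theorem:main}\ref{main:2}). If the $R$-matrix of a simple module $M$
has degree zero, then the length of its reductions is bounded in terms of the endomorphism rings of the powers of $M$
(Theorem~\ref{theorem:length}). The conjectures of Kleshchev--Ram and James for real modules are
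Corollaries~\ref{corollary:canonical} and~\ref{corollary:Hecke}.

Two things are not proved here. We do not remove the hypothesis on affinizations in the non-symmetric case. We also do not prove the converse
statement that every real simple module in characteristic $p$ comes from characteristic zero.

\section{Notation and definitions}

\subsection{General} Throughout the paper, $\OO$ is a discrete valuation ring with valuation $v$, field of fractions $K$
and residue field $\F$. There is no assumption on the characteristics of these fields. The letter $\kk$ denotes one of $\OO$, $K$, $\F$.
Gradings are $\Z$-gradings. Submodules of graded modules are assumed graded, but homomorphisms need not preserve degrees.

By the Krull--Akizuki theorem, any finite extension $K'$ of $K$ is the field of fractions of a discrete valuation ring $\OO'$
dominating $\OO$. To {\it enlarge $\OO$} means to replace it with such a ring $\OO'$. We then extend $v$ to a $\Q$-valued valuation.

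\subsection{Quiver Hecke algebras}\label{KLR} Let $(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix
with simple roots $\alpha_i$ and symmetric form $(\alpha_i,\alpha_j)=d_ia_{ij}$, where the $d_i$ are positive integers.
We fix polynomials $Q_{ij}\in\OO[t,u]$ such that $Q_{ii}=0$ and $Q_{ij}(t,u)=Q_{ji}(u,t)$. For $i\ne j$, we require that
$Q_{ij}$ be homogeneous of degree $-2(\alpha_i,\alpha_j)$, where $\deg t=2d_i$ and $\deg u=2d_j$, and that
\begin{equation}\label{eq:units}
\text{the coefficients of $t^{-a_{ij}}$ and $u^{-a_{ji}}$ in $Q_{ij}$ be units of $\OO$.}
\end{equation}

Let $\beta$ be a sum of $n$ simple roots and $I^\beta:=\{\nu\in I^n\mid\alpha_{\nu_1}+\cdots+\alpha_{\nu_n}=\beta\}$.
We write $s_a$ for the transposition $(a,a+1)\in S_n$. The {\it quiver Hecke algebra} $R_\kk(\beta)$
(cf.~\cite{KL1},~\cite{KL2},~\cite{R1}) is generated by orthogonal idempotents $e(\nu)$, $\nu\in I^\beta$, with sum $1$,
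elements $x_1,\ldots,x_n$ commuting with each other and with all $e(\nu)$, and elements $\tau_1,\ldots,\tau_{n-1}$, subject to
\begin{gather*}
\tau_ae(\nu)=e(s_a\nu)\tau_a,\qquad \tau_a\tau_b=\tau_b\tau_a\ \text{ if }|a-b|>1,\\
\tau_a^2e(\nu)=Q_{\nu_a\nu_{a+1}}(x_a,x_{a+1})e(\nu),\\
(\tau_ax_b-x_{s_a(b)}\tau_a)e(\nu)=\delta_{\nu_a,\nu_{a+1}}(\delta_{b,a+1}-\delta_{b,a})e(\nu),\\
(\tau_{a+1}\tau_a\tau_{a+1}-\tau_a\tau_{a+1}\tau_a)e(\nu)
=\delta_{\nu_a,\nu_{a+2}}\frac{Q_{\nu_a\nu_{a+1}}(x_a,x_{a+1})-Q_{\nu_a\nu_{a+1}}(x_{a+2},x_{a+1})}{x_a-x_{a+2}}\,e(\nu).
\end{gather*}
It is graded by $\deg e(\nu)=0$, $\deg x_ae(\nu)=2d_{\nu_a}$ and $\deg\tau_ae(\nu)=-(\alpha_{\nu_a},\alpha_{\nu_{a+1}})$.
We call it {\it symmetric} if all $d_i=1$ and each $Q_{ij}$ is a polynomial in $t-u$.

Choosing a reduced expression for each $w\in S_n$, we get elements $\tau_w$. The products
$\tau_wx_1^{m_1}\cdots x_n^{m_n}e(\nu)$ form a $\kk$-basis of $R_\kk(\beta)$ by~\cite{R1}.
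In particular, the grading is bounded below and each homogeneous component has finite rank.

\subsection{Convolution and characters} Let $A$ be an $R_\kk(\beta)$-module and $B$ be an $R_\kk(\gamma)$-module.
Their {\it convolution} $A\circ B$ is the $R_\kk(\beta+\gamma)$-module induced from the
$R_\kk(\beta)\otimes R_\kk(\gamma)$-module $A\otimes B$. By the basis theorem,
\begin{equation}\label{eq:shuffle}
A\circ B=\bigoplus\nolimits_w\tau_w\otimes(A\otimes B),
\end{equation}
where $w$ runs over the shuffles, that is, the shortest coset representatives. This decomposition is natural in $A$ and $B$,
so convolution is exact. A similar decomposition holds for any number of factors.

If $A$ is free of finite rank over $\kk$, then its {\it character} $\ch A$ is the formal sum of the words $\nu$ with coefficients
$\mathop{\rm rk}e(\nu)A$. We do not require here that $A$ be graded. By~(\ref{eq:shuffle}), $\ch(A\circ B)$ is the shuffle product of $\ch A$ and $\ch B$.
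This product is commutative and has no zero divisors over $\Z$.

\begin{proposition}[\text{\cite{KL1},~\cite{KL2},~\cite{R2}}]\label{proposition:simple}
Over a field, every simple graded module over a quiver Hecke algebra is finite dimensional and is absolutely simple even as an ungraded module.
The characters of the simple graded modules, taken up to isomorphism and shift, are linearly independent.
\end{proposition}

Hence the character of a finite dimensional graded module determines its composition factors up to shifts, and
its length does not change under field extensions. In what follows, ``simple module'' means ``simple graded module''.

Let $X$ be a finite dimensional graded $R_K(\beta)$-module. A {\it lattice} in $X$ is a graded $R_\OO(\beta)$-submodule $X_\OO$
that is finitely generated over $\OO$ and spans $X$. Any homogeneous basis of $X$ generates one.
We call $\overline X:=\F\otimes_\OO X_\OO$ a {\it reduction} of $X$. As $\ch\overline X=\ch X$, its composition factors are independent
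of the lattice up to shifts. To study them, we are free to enlarge $\OO$ and to choose any lattice.

\subsection{$R$-matrices} We recall the construction from~\cite[Section~1.3]{KKK}. Define $\phi_a\in R_\kk(\beta)$ by
$\phi_ae(\nu)=(\tau_ax_a-x_a\tau_a)e(\nu)$ if $\nu_a=\nu_{a+1}$ and $\phi_ae(\nu)=\tau_ae(\nu)$ otherwise.
These elements satisfy the braid relations and
\begin{equation}\label{eq:phi}
\begin{gathered}
\phi_ae(\nu)=e(s_a\nu)\phi_a,\qquad\phi_ax_b=x_{s_a(b)}\phi_a,\\
\phi_a^2e(\nu)=\bigl(Q_{\nu_a\nu_{a+1}}(x_a,x_{a+1})+\delta_{\nu_a,\nu_{a+1}}\bigr)e(\nu).
\end{gathered}
\end{equation}
The {\it $R$-matrix} $\RR_{A,B}:A\circ B\to B\circ A$ is the homomorphism taking $f\otimes g$ to $\phi_w(g\otimes f)$,
where $w$ is the shuffle that interchanges the two blocks. The following properties come from identities between the elements $\phi_w$,
so they hold over $\OO$ and, apart from homogeneity, for ungraded modules.

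\begin{proposition}[\text{\cite[Section~1.3]{KKK}}]\label{proposition:R}
\begin{enumerate}
\item\label{R:1} $\RR_{A,B}$ is natural in $A$ and $B$. It is homogeneous if $A$ and $B$ are graded.
\item\label{R:2} $\RR_{A\circ A',B}=(\RR_{A,B}\circ\id_{A'})\,(\id_A\circ\RR_{A',B})$.
\item\label{R:3} $\RR_{B,A}\RR_{A,B}$ is induced by the endomorphism of $A\otimes B$ that acts on $e(\nu)A\otimes e(\mu)B$ as
$$
\prod_{a,b\,:\;\nu_a\ne\mu_b}Q_{\nu_a\mu_b}(x_a\otimes1,1\otimes x_b).
$$
\end{enumerate}
\end{proposition}
\noindent
Here and below, $\circ$ always denotes convolution, and composition is written by juxtaposition.
We shall need one more fact, which holds for arbitrary quiver Hecke algebras.

\begin{proposition}[\text{\cite[Lemma~3.1]{KKKO1}}]\label{proposition:three}
Let $A$, $B$, $C$ be finite dimensional graded modules over a field. Let $U\subset A\circ B$ and $V\subset B\circ C$ be submodules such that
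$U\circ C\subset A\circ V$ in $A\circ B\circ C$. Then there is a submodule $N\subset B$ such that $U\subset A\circ N$ and $N\circ C\subset V$.
\end{proposition}

\section{Affinizations over a valuation ring}

\subsection{Regular families} We use the following form of the definition from~\cite{KP}, which makes sense over $\OO$.

\begin{definition}\label{definition:family}
A family over $\kk$ is a nonzero graded $R_\kk(\beta)[z]$-module $\MM$ having a finite homogeneous $\kk[z]$-basis,
where $z$ is a central variable of positive degree. We set $\MM_0:=\MM/z\MM$ and $\MM_1:=\MM/(z-1)\MM$.
The family is called regular if all $x_a$ act invertibly on $\MM_1$.
An affinization of a simple module $M$ over a field is a regular family $\MM$ over this field with $\MM_0\cong M$.
\end{definition}

The module $\MM_0$ is graded, the module $\MM_1$ is not, and $\ch\MM_0=\ch\MM_1$.
A regular family $\MM$ over $\OO$ gives regular families $K\otimes\MM$ and $\overline\MM:=\F\otimes\MM$.

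{\bf Remark.} In~\cite{KP}, regularity is replaced with the condition that each central element
$\mathfrak p_i=\sum_\nu e(\nu)\prod_{\nu_a=i}x_a$ acts on $\MM$ by a nonzero map. If $\MM_0$ is simple, then this is the same condition.
Indeed, any homogeneous endomorphism of the family is scalar modulo $z$, so by induction on the degree it is a scalar multiple of a power of $z$.
Moreover, $\prod_i\mathfrak p_i=x_1\cdots x_n$.

In the symmetric case, the substitution $x_a\mapsto x_a+z$, where $\deg z=2$, preserves the defining relations.
Let $A\ne0$ be a graded module that is free of finite rank over $\kk$. This substitution turns
\begin{equation}\label{eq:Az}
A_z:=\kk[z]\otimes A
\end{equation}
into a family. It is regular, since the $x_a$ are nilpotent on $A$. So in the symmetric case every simple module has an affinization,
and every lattice has the form $\MM_0$ for a regular family over $\OO$.
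The rest of this section is needed only in the non-symmetric case.

\subsection{Rescaling of eigenvalues} The eigenvalues of the $x_a$ on the module $\MM_1$ of an affinization over $K$ can have arbitrary valuations.
We first get rid of this.

\begin{lemma}\label{lemma:rescale}
Let $X$ be a finite dimensional ungraded $R_K(\beta)$-module on which all $x_a$ are invertible. After enlarging $\OO$,
there is an ungraded $R_K(\beta)$-module $Y$ such that $\ch Y=\ch X$ and all eigenvalues of the $x_a$ on $Y$ are units of $\OO$.
\end{lemma}
\begin{proof}
We can assume that $K$ contains all eigenvalues of the $x_a$. Call a pair $(\nu,\xi)\in I^\beta\times(K^\times)^n$ a {\it weight}.
Denote by $X(\nu,\xi)$ the generalized eigenspace of $x_1,\ldots,x_n$ in $e(\nu)X$ with eigenvalues $\xi_1,\ldots,\xi_n$.
If $\nu_a\ne\nu_{a+1}$, then $\tau_a$ maps this space to $X(s_a\nu,s_a\xi)$. In any case, $\tau_a$ commutes with the $s_a$-invariant polynomials. Hence
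\begin{equation}\label{eq:weights}
\tau_aX(\nu,\xi)\subset X(\nu,\xi)+X(s_a\nu,s_a\xi).
\end{equation}
So $X$ is a direct sum of modules each having all its weights in one $S_n$-orbit, and we can assume that $X$ is one of them.

The {\it slope} of a weight at position $a$ is $v(\xi_a)/2d_{\nu_a}$. Let $\sigma_1<\cdots<\sigma_r$ be the slopes that occur,
and let $\beta_j$ be the sum of the roots $\alpha_{\nu_a}$ over all positions of slope $\sigma_j$. These data are the same for all weights of our orbit.
Call a weight {\it sorted} if its slopes weakly increase. By~(\ref{eq:weights}), the sum $X^+$ of the sorted weight spaces is a module over
$R_K(\beta_1)\otimes\cdots\otimes R_K(\beta_r)$. We claim that the natural map
\begin{equation}\label{eq:ind}
\Ind X^+\to X
\end{equation}
is an isomorphism.

Filter the decomposition~(\ref{eq:shuffle}) of $\Ind X^+$ by the length of $w$. This filtration is stable under the $x_a$, and
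the summand $\tau_w\otimes X^+$ contributes the weights of $X^+$ permuted by $w$. They are not sorted unless $w=1$.
Therefore~(\ref{eq:ind}) is bijective on sorted weight spaces.

Now suppose that a weight $(\nu,\xi)$ has different slopes at $a$ and $a+1$. If $\nu_a\ne\nu_{a+1}$, then
$Q_{\nu_a\nu_{a+1}}(\xi_a,\xi_{a+1})\ne0$. Indeed, by homogeneity and~(\ref{eq:units}), the pure power of the variable with the smaller slope
has strictly smaller valuation than any other term. By~(\ref{eq:phi}), the element $\phi_a$ thus defines a bijection between the weight
spaces for $(\nu,\xi)$ and $(s_a\nu,s_a\xi)$ in any finite dimensional module. This is also true if $\nu_a=\nu_{a+1}$.
Every weight can be sorted by such steps, and our claim follows.

Enlarge $\OO$ so that there are $t_j\in K^\times$ with $v(t_j)=\sigma_j$. Twist the action of $R_K(\beta_j)$ on $X^+$ by the automorphism
that multiplies each homogeneous element $f$ by $t_j^{-\deg f}$. The action of the idempotents does not change,
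and all eigenvalues of the $x_a$ become units. We take for $Y$ the module induced from this twisted module.
By~(\ref{eq:shuffle}) and~(\ref{eq:ind}), it has the required properties.
\end{proof}

\subsection{Construction of the family}

\begin{lemma}\label{lemma:integral}
Let $M$ be a simple $R_K(\beta)$-module having an affinization. After enlarging $\OO$, there is a regular family $\MM$ over $\OO$
such that $\MM_0$ is a lattice in $M$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemma:rescale} to the fibre of the affinization at $z=1$. We get a module $Y$ with $\ch Y=\ch M$ on which all $x_a$ have unit eigenvalues.
These operators are integral over $\OO$. By the basis theorem, the image of $R_\OO(\beta)$ in $\End_K(Y)$ is finitely generated over $\OO$.
So $Y$ is spanned by an $R_\OO(\beta)$-submodule $Y_\OO$ that is free of finite rank over $\OO$.
Each $x_a$ is invertible on $Y_\OO$, since its determinant is a unit.

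For $m\in\Z$, we set
$$
F_m:=Y_\OO\cap\sum\nolimits_{l\le m}R_K(\beta)_l\,Y.
$$
This is an increasing filtration with $F_m=0$ for $m\ll0$, $F_0=Y_\OO$ and $R_\OO(\beta)_lF_m\subset F_{m+l}$.
The quotients $F_m/F_{m-1}$ are torsion free and hence free. Let $\deg z=1$ and
$$
\MM:=\bigoplus\nolimits_{m\in\Z}F_m\,z^m,
$$
where $f\in R_\OO(\beta)_l$ acts by $yz^m\mapsto(fy)z^{m+l}$. Lifting bases of the quotients $F_m/F_{m-1}$, we get a homogeneous $\OO[z]$-basis of $\MM$.
As $\MM_1\cong Y_\OO$, the family $\MM$ is regular. The graded module $K\otimes\MM_0$ has character $\ch M$.
By Proposition~\ref{proposition:simple}, it is isomorphic to $M$ after a shift of the grading of $\MM$.
\end{proof}

\section{Reduction of $R$-matrices}

\subsection{Determinant} Let $\MM$ be a regular family over $\kk$, and let $A\ne0$ be a graded $R_\kk(\gamma)$-module
that is free of finite rank over $\kk$. By~(\ref{eq:shuffle}), the modules $A\circ\MM$ and $\MM\circ A$ have homogeneous $\kk[z]$-bases of the same
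cardinality. The map $\RR_{A,\MM}$ between them is $\kk[z]$-linear by Proposition~\ref{proposition:R}\ref{R:1}.

\begin{lemma}\label{lemma:det}
With respect to these bases, $\det\RR_{A,\MM}=uz^m$ for some unit $u\in\kk$ and some $m\ge0$.
\end{lemma}
\begin{proof}
The map is homogeneous, so its determinant is $uz^m$ for some $u\in\kk$. Setting $z=1$, we get $u=\det\RR_{A,\MM_1}$.
It is therefore enough to prove that $\RR_{\MM_1,A}\RR_{A,\MM_1}$ is invertible over $\kk$.

By Proposition~\ref{proposition:R}\ref{R:3}, it suffices to prove that each operator $Q_{ij}(x_a\otimes1,1\otimes x_b)$ with $i\ne j$
is invertible on $A\otimes\MM_1$. The operator $x_a$ is nilpotent on $A$, as $A$ is graded of finite rank.
So our operator is the sum of $Q_{ij}(0,1\otimes x_b)$ and a nilpotent operator commuting with it.
By~(\ref{eq:units}), the first summand is a unit times a power of $1\otimes x_b$. It is invertible, since $\MM$ is regular.
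\end{proof}

In particular, $\RR_{A,\MM}\ne0$. So we can write $\RR_{A,\MM}=z^s\RR'$, where $\RR'$ is a homomorphism not divisible by $z$.
As in~\cite{KKK} and~\cite{KP}, we set $z=0$ in $\RR'$ and get a nonzero homogeneous homomorphism
$$
\rr_{A,\MM}:A\circ\MM_0\to\MM_0\circ A.
$$
This construction commutes with the passage from $\OO$ to $K$. The following lemma gives a condition under which it also commutes with the passage to $\F$.

\begin{lemma}\label{lemma:unit}
Let $\kk=\OO$. If $\rr_{A,\MM}$ is invertible over $K$, then it is invertible over $\OO$.
In that case, its reduction is $\rr_{\overline A,\overline\MM}$, where $\overline A:=\F\otimes A$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:det}, we have $\det\RR'=uz^{m'}$ with $u\in\OO^\times$. The value of this polynomial at $z=0$ is $\det\rr_{A,\MM}$,
which is nonzero by hypothesis. Hence $m'=0$ and $\det\rr_{A,\MM}=u$. So the reduction of $\RR'$ is not divisible by $z$.
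As $\RR_{\overline A,\overline\MM}$ is the reduction of $z^s\RR'$, the second statement follows.
\end{proof}

\subsection{Submodules} In this subsection, $\LL$ is a regular family over a field and $L:=\LL_0$. We do not assume that $L$ is simple.

\begin{lemma}\label{lemma:natural}
Let $A\ne0$ be a finite dimensional graded module.
\begin{enumerate}
\item\label{natural:1} $\rr_{A,\LL}(N\circ L)\subset L\circ N$ for any submodule $N\subset A$.
\item\label{natural:2} If $\rr_{A,\LL}$ is invertible, then so is $\rr_{D,\LL}$ for any nonzero subquotient $D$ of $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{natural:1} Write $\RR_{A,\LL}=z^s\RR'$ as above. By naturality, $z^s\RR'(N\circ\LL)\subset\LL\circ N$.
The quotient $\LL\circ(A/N)$ has no $z$-torsion, whence $\RR'(N\circ\LL)\subset\LL\circ N$. It remains to set $z=0$.

\ref{natural:2} Comparing dimensions, we see that the inclusion in~\ref{natural:1} is now an equality for every $N$.
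Let $D=N'/N$. Then $\RR'$ induces a map $D\circ\LL\to\LL\circ D$ that is bijective at $z=0$.
This map multiplied by $z^s$ is $\RR_{D,\LL}$. So its value at $z=0$ is $\rr_{D,\LL}$.
\end{proof}

The following lemma is a variant of the argument in~\cite[Section~3]{KKKO1}.

\begin{lemma}\label{lemma:scalar}
Suppose that $\rr_{L,\LL}=c\cdot\id$ for a scalar $c$.
\begin{enumerate}
\item\label{scalar:1} $L$ is simple.
\item\label{scalar:2} If $D$ is simple and $\rr_{D,\LL}$ is invertible, then $D\circ L$ is simple.
\item\label{scalar:3} All convolution powers $L^{\circ k}$ are simple.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{scalar:1} Let $N$ be a submodule of $L$. As $c\ne0$, Lemma~\ref{lemma:natural}\ref{natural:1} gives $N\circ L\subset L\circ N$ in $L\circ L$.
Taking the summand $w=1$ in~(\ref{eq:shuffle}), we get $N\otimes L\subset L\otimes N$ in $L\otimes L$. Hence $N=0$ or $N=L$.

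\ref{scalar:2} By Proposition~\ref{proposition:R}\ref{R:2}, we have
\begin{equation}\label{eq:hexagon}
\rr_{D\circ L,\LL}=c\,(\rr_{D,\LL}\circ\id_L).
\end{equation}
Let $V$ be a submodule of $D\circ L$. By~(\ref{eq:hexagon}) and Lemma~\ref{lemma:natural}\ref{natural:1}, we get
$\rr_{D,\LL}(V)\circ L\subset L\circ V$ in $L\circ D\circ L$. Proposition~\ref{proposition:three} yields a submodule $N\subset D$ such that
$\rr_{D,\LL}(V)\subset L\circ N$ and $N\circ L\subset V$. If $N=0$, then $V=0$. If $N=D$, then $V=D\circ L$.

\ref{scalar:3} By induction, formula~(\ref{eq:hexagon}) gives $\rr_{L^{\circ k},\LL}=c^k\cdot\id$. So we can apply~\ref{scalar:2} repeatedly.
\end{proof}

\subsection{Real modules}

\begin{theorem}\label{theorem:main}
Let $M$ be a real simple $R_K(\beta)$-module. If the quiver Hecke algebra is not symmetric, assume that $M$ has an affinization.
Let $\overline M$ be any reduction of $M$.
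\begin{enumerate}
\item\label{main:1} $\overline M$ and all its convolution powers are simple. In particular, $\overline M$ is real.
\item\label{main:2} Let $X$ be a simple $R_K(\gamma)$-module such that $X\circ M$ is simple. Then $D\circ\overline M$ is simple
for every composition factor $D$ of $\overline X$. The map $D\mapsto D\circ\overline M$ is a multiplicity preserving bijection
between the composition factors of $\overline X$ and those of $\overline{X\circ M}$, taken up to isomorphism and shift.
\end{enumerate}
\end{theorem}
\begin{proof}
We can enlarge $\OO$ and choose the lattices as we like. By~(\ref{eq:Az}) in the symmetric case and by Lemma~\ref{lemma:integral} in general,
there is a regular family $\MM$ over $\OO$ such that $M_\OO:=\MM_0$ is a lattice in $M$.

\ref{main:1} The map $\rr_{M_\OO,\MM}$ is a nonzero endomorphism of the lattice $M_\OO\circ M_\OO$ in the absolutely simple module $M\circ M$.
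So it equals $c\cdot\id$ for some nonzero $c\in\OO$. By Lemma~\ref{lemma:unit}, the element $c$ is a unit and
$\rr_{\overline M,\overline\MM}=\bar c\cdot\id$. It remains to apply Lemma~\ref{lemma:scalar} to $\LL=\overline\MM$.

\ref{main:2} The module $M\circ X$ has the same character as $X\circ M$, so it is also simple. Take a lattice $X_\OO$ in $X$.
The nonzero map $\rr_{X_\OO,\MM}$ is then invertible over $K$. By Lemma~\ref{lemma:unit}, the map $\rr_{\overline X,\overline\MM}$ is invertible.
By Lemma~\ref{lemma:natural}\ref{natural:2}, so is $\rr_{D,\overline\MM}$ for every composition factor $D$ of $\overline X$.
Hence $D\circ\overline M$ is simple by Lemma~\ref{lemma:scalar}\ref{scalar:2}.

Convolution with $\overline M$ therefore takes a composition series of $\overline X$ to a composition series of $\overline X\circ\overline M$,
which is a reduction of $X\circ M$. Finally, $\ch(D\circ\overline M)$ determines $\ch D$, as the shuffle product has no zero divisors.
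\end{proof}

{\bf Remark.} The fields $K$ and $\F$ may have the same characteristic. So the theorem also applies to specializations of the coefficients of the
polynomials $Q_{ij}$ along a curve, as long as~(\ref{eq:units}) holds.

\subsection{Modules with $R$-matrix of degree zero} Suppose now that the algebra is symmetric. For a simple module $M$, we denote by $\Lambda(M,M)$
the degree of the endomorphism $\rr_{M,M_z}$ of $M\circ M$, as in~\cite{KKKO2}. This degree is zero for real modules.
It is also zero for some other modules, for example if $M\circ M$ is a direct sum of two simple modules that are not shifts of each other.
For real $M$, the case $k=2$ of the following theorem shows again that $\overline M$ is simple.

\begin{theorem}\label{theorem:length}
Let $M$ be a simple module over a symmetric algebra $R_K(\beta)$ such that $\Lambda(M,M)=0$.
If $\dim_K\End(M^{\circ k})<k!$, then every reduction of $M$ has fewer than $k$ composition factors.
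\end{theorem}
\begin{proof}
Take a lattice $M_\OO$ and set $\MM:=(M_\OO)_z$ and $\rr:=\rr_{M_\OO,\MM}$. Choose homogeneous bases of $M_\OO\circ\MM$ and $\MM\circ M_\OO$
that lift the same basis of $M_\OO\circ M_\OO$. As $\rr$ has degree zero, the determinant of the corresponding map $\RR'$ has degree zero.
By Lemma~\ref{lemma:det}, it is a unit of $\OO$. So $\rr$ is invertible over $\OO$.

Any submodule $N'\subset\overline M$ gives a submodule $N'_z\subset\overline\MM$. As in Lemma~\ref{lemma:natural},
naturality of the $R$-matrix in both arguments and comparison of dimensions give
\begin{equation}\label{eq:swap}
\bar\rr(N\circ N')=N'\circ N
\end{equation}
for all submodules $N,N'\subset\overline M$. For each $w\in S_k$, choose a reduced expression and let $\rr_w$ be the corresponding
product of the maps $\rr$ applied to neighbouring factors of $M_\OO^{\circ k}$. By hypothesis, the $k!$ maps $\rr_w$ are linearly dependent over $K$.
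After scaling, we get a relation $\sum_wc_w\rr_w=0$, where all $c_w\in\OO$ and $c_y$ is a unit for some $y$.

Suppose that there is a chain $0=N_0\subsetneq N_1\subsetneq\cdots\subsetneq N_k\subset\overline M$ of submodules.
Let $U$ be the convolution of $N_1,\ldots,N_k$ in the order for which $\bar\rr_y(U)=N_1\circ\cdots\circ N_k$.
Applying our relation to $U$ and using~(\ref{eq:swap}), we get
$N_1\circ\cdots\circ N_k\subset\sum_{\sigma\ne1}N_{\sigma(1)}\circ\cdots\circ N_{\sigma(k)}$.
Taking the summand of the trivial shuffle, we obtain
$$
N_1\otimes\cdots\otimes N_k\subset\sum\nolimits_{\sigma\ne1}N_{\sigma(1)}\otimes\cdots\otimes N_{\sigma(k)}.
$$
Choose linear functions $f_j$ on $\overline M$ that vanish on $N_{j-1}$ but not on $N_j$. Every $\sigma\ne1$ satisfies $\sigma(j)<j$ for some $j$.
So $f_1\otimes\cdots\otimes f_k$ vanishes on the right-hand side but not on the left-hand side, which is a contradiction.
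\end{proof}

\section{Characters of simple modules}

\subsection{Dual canonical basis} Consider a finite quiver without loops having $h_{ij}$ arrows from $i$ to $j$, and set
$Q_{ij}(t,u):=(u-t)^{h_{ij}}(t-u)^{h_{ji}}$ for $i\ne j$. The corresponding symmetric quiver Hecke algebras are defined over $\Z$.
Over any field, the Grothendieck ring of finite dimensional graded modules is identified by means of graded characters with
the integral form of the quantum unipotent coordinate ring~\cite{KL1},~\cite{KL2}. Let $\mathbf B^*$ be its dual canonical basis.
An element $b\in\mathbf B^*$ is called {\it real} if $b^2\in q^{\Z}\,\mathbf B^*$.

\begin{proposition}[\text{\cite{VV},~\cite{R2}}]\label{proposition:VV}
Over a field of characteristic zero, the classes of the self-dual simple modules are the elements of $\mathbf B^*$.
\end{proposition}

\begin{corollary}\label{corollary:canonical}
Every real element of $\mathbf B^*$ is the class of a real simple module over every field.
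\end{corollary}
\begin{proof}
By Proposition~\ref{proposition:VV}, a real element $b$ is the class of a real simple module $M$ over~$\Q$.
Apply Theorem~\ref{theorem:main}\ref{main:1} to $M$ and $\OO=\Z_{(p)}$. The reduction is a real simple module over $\Z/p\Z$ with the same graded character.
By Proposition~\ref{proposition:simple}, we can pass from prime fields to arbitrary fields.
\end{proof}

For Dynkin quivers, this is the conjecture of Kleshchev and Ram for real modules. In particular, every counterexample to that conjecture
in types $A$, $D$, $E$ is an imaginary vector in the sense of~\cite{L}.

\subsection{Hecke algebras and symmetric groups} Let $e\ge2$ and let $\zeta\in\C$ be a primitive $e$th root of unity.
Let $F$ be a field of characteristic $p$, and let $\xi\in F^\times$ be such that $e$ is the least positive integer with $1+\xi+\cdots+\xi^{e-1}=0$.
For a dominant weight $\lambda$ of type $A^{(1)}_{e-1}$, denote by $H^\lambda_n(\C,\zeta)$ and $H^\lambda_n(F,\xi)$ the cyclotomic Hecke algebras,
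the latter being degenerate if $\xi=1$. If $\lambda$ is a fundamental weight, then these are the Hecke algebras of $S_n$,
and for $\xi=1$ and $e=p$ we get the group algebra $FS_n$. The {\it formal character} of a module records the dimensions of the generalized
eigenspaces of the Jucys--Murphy elements, indexed by words in $\Z/e\Z$.

\begin{proposition}[\text{\cite{BK}}]\label{proposition:BK}
Each of these algebras is isomorphic to the direct sum, over all $\beta$ of height $n$, of the quotients of the symmetric
quiver Hecke algebras $R(\beta)$ of type $A^{(1)}_{e-1}$ by the relations $x_1^{(\lambda,\alpha_{\nu_1})}e(\nu)=0$.
Under this isomorphism, the formal character of a module becomes its character.
\end{proposition}

Any $H^\lambda_n(\C,\zeta)$-module $D$ is a module over the affine Hecke algebra of rank $n$ with parameter $\zeta$.
We call a simple module $D$ {\it real} if the module induced from $D\otimes D$ to the affine Hecke algebra of rank $2n$ is simple.

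\begin{corollary}\label{corollary:Hecke}
Let $D$ be a real simple $H^\lambda_n(\C,\zeta)$-module. For every $F$ and $\xi$ as above, there is a simple $H^\lambda_n(F,\xi)$-module
with the same formal character, and hence the same dimension, as $D$.
\end{corollary}
\begin{proof}
Simple modules over a finite dimensional graded algebra are gradable. So by Propositions~\ref{proposition:BK} and~\ref{proposition:simple},
the module $D$ comes from a simple $R_\Q(\beta)$-module $M$ satisfying the cyclotomic relations. The module induced from $D\otimes D$ has formal
character $\ch(M\circ M)$, by the shuffle formula for affine Hecke algebras. It is simple and all its eigenvalues are powers of $\zeta$,
so it factors through some cyclotomic quotient. Thus $\ch(M\circ M)$ is the character of a simple module, and $M$ is real.

By Theorem~\ref{theorem:main}\ref{main:1}, the reduction of $M$ modulo $p$ is simple. It still satisfies the cyclotomic relations.
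It remains to extend scalars to $F$ and apply Proposition~\ref{proposition:BK}.
\end{proof}

In other words, the row of the adjustment matrix that corresponds to $D$ is a row of the identity matrix.
This is the conclusion of James's conjecture for $D$, and it holds with no condition relating $p$ to the weight of the block.

\end{document}
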